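\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{ass}{Assumption}

\begin{document}

\title{From the quenched survival asymptotics to the law of the surviving particle in the trapping problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Brownian particle, with or without drift, is conditioned to survive until time $t$ in a fixed stationary ergodic field of soft traps. We describe its motion on bounded time intervals as $t\to\infty$, by proving ratio limit theorems for the survival probability. No mixing is assumed. In every dimension, each limit point is a Doob transform whose direction of escape is governed by a vector independent of the environment. In the plane, this vector and the environment determine the limit. For isotropic Poissonian traps in the plane, the conditioned law converges in probability if and only if the drift is at least critical. Without drift it converges in distribution, and the direction of escape is uniform.
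\end{abstract}

\section{Introduction and main results}

Let $V_\omega\ge0$ be a stationary ergodic random field on $\R^d$, $d\ge2$, with law $\P$. Let $(X_t,P_x)$ be the Brownian motion generated by $\Delta$, with filtration $(\F_t)$, and put $A_t=\int_0^tV_\omega(X_s)\,ds$. For $q\in\R^d$ we consider
\begin{equation}
u_q(t,x)=E_x\bigl[e^{q\cdot X_t-A_t}\bigr],\qquad
dQ_{t}=\frac{e^{q\cdot X_t-A_t}}{u_q(t,0)}\,dP_0 .
\end{equation}
The function $u_q$ solves $\partial_tu=\Delta u-V_\omega u$ with $u(0,x)=e^{q\cdot x}$. Up to the factor $e^{q\cdot x+|q|^2t}$, it is the survival probability of a particle with drift $2q$ that is killed at rate $V_\omega$. The measure $Q_t$, which depends on $q$ and $\omega$, is the law of this particle conditioned to be alive at time $t$.

Fukushima~\cite{F09} derived the almost sure order of $\log u_0(t,x)$ from the Lifshitz tail of the integrated density of states $N$ of $-\Delta+V_\omega$. Such asymptotics are the same for all $x$, and they do not tell how the surviving particle sets off. Indeed, for $T<t$,
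\begin{equation}\label{density}
\frac{dQ_t}{dP_0}\Big|_{\F_T}=e^{-A_T}\,\frac{u_q(t-T,X_T)}{u_q(t,0)},
\end{equation}
so this question is about \emph{ratios} of survival probabilities. Our aim is to find the limits of these ratios. We need only a moment condition.

\begin{ass}\label{moment}
$\E\bigl[\esssup_{x\in[0,1]^d}V_\omega(x)^d\bigr]<\infty$.
\end{ass}

Let us recall the Lyapunov exponents. Let $T_y$ be the entrance time of the closed unit ball centered at $y$, and for $\lambda\ge0$ let
\[
e_\lambda(x,y)=E_x\bigl[e^{-A_{T_y}-\lambda T_y};\,T_y<\infty\bigr].
\]
There is a deterministic, convex, positively homogeneous function $\alpha_\lambda$ such that
\begin{equation}\label{shape}
\P\text{-a.s.}\quad -\log e_\lambda(0,y)=\alpha_\lambda(y)+o(|y|)\quad\text{as }|y|\to\infty;
\end{equation}
see Lemma~\ref{lem-shape}. Clearly $\alpha_\lambda(y)\ge\sqrt\lambda\,|y|$. We set
\[
K_\lambda=\{p\in\R^d:\ p\cdot y\le\alpha_\lambda(y)\text{ for all }y\}.
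\]

\begin{ass}\label{admissible}
The pair $(q,\lambda)$ is such that $\alpha_\lambda(y)>0$ for $y\ne0$, and one of the following holds:
\begin{itemize}
\item[(A)] $q$ is an extreme point of $K_\lambda$;
\item[(B)] $\lambda=0$, $q\in K_0$, and $N(E)>0$ for every $E>0$.
\end{itemize}
\end{ass}

The positivity of $\alpha_\lambda$ is automatic for $\lambda>0$. The last condition in (B) says that the spectrum starts at $0$, and it follows from any Lifshitz lower bound. For the isotropic Poissonian model, every $q$ is covered (Section~\ref{Poisson}).

The limits will be positive solutions of
\begin{equation}\label{eq}
\Delta h=(V_\omega+\lambda)h\quad\text{in }\R^d,\qquad h(0)=1 .
\end{equation}
We identify $\omega$ with $V_\omega$, an element of the Polish space $\Omega$ of nonnegative functions in $L^d_{\rm loc}$, on which the translations $\tau_y$ act. Let $\CC$ be the space of continuous functions vanishing at $0$, with locally uniform convergence. Translations act continuously on $\Omega\times\CC$ by
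\[
(\omega,v)\mapsto\bigl(\tau_y\omega,\ v(y+\cdot)-v(y)\bigr).
\]
A \emph{stationary solution} is an invariant probability measure on $\Omega\times\CC$, with first marginal $\P$, under which $h=e^v$ solves \eqref{eq}. It has a possibly random \emph{slope} $\xi$, defined by $v(x)=\xi\cdot x+o(|x|)$; see Lemma~\ref{lem-slope}. We write $P^h$ for the Doob transform, which has density $e^{-A_T-\lambda T}h(X_T)$ with respect to $P_0$ on $\F_T$. It is the diffusion generated by $\Delta+2\nabla\log h\cdot\nabla$. Finally, put
\[
v_t(x)=\log\frac{u_q(t,x)}{u_q(t,0)} .
\]

Our first result holds in all dimensions.

\begin{thm}\label{thm-all}
Suppose that Assumptions~\ref{moment} and~\ref{admissible} hold.
\begin{itemize}
\item[(i)] $\P$-almost surely, locally uniformly in $(s,x)\in\R\times\R^d$,
\[
\frac{u_q(t+s,x)}{u_q(t,x)}\to e^{\lambda s}\quad\text{as }t\to\infty .
\]
\item[(ii)] Every sequence of times tending to infinity has a subsequence along which $(\omega,v_t)$ converges in law to a stationary solution $(\omega,\log h)$. Its slope $\xi$ lies in $\partial K_\lambda$, is independent of $\omega$, and has mean $q$.
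\item[(iii)] Along such a subsequence, $(\omega,Q_t(\Gamma))$ converges in law to $(\omega,P^h(\Gamma))$ for every $T$ and $\Gamma\in\F_T$. Almost surely under $P^h$,
\[
|X_s|\to\infty\quad\text{and}\quad\alpha_\lambda(X_s)-\xi\cdot X_s=o(|X_s|)\quad\text{as }s\to\infty .
\]
\end{itemize}
\end{thm}

When $K_\lambda$ is a ball, the last assertion means that $X_s/|X_s|\to\xi/|\xi|$. Our second result identifies the limits in the plane.

\begin{thm}\label{thm-plane}
Let $d=2$ and suppose that Assumptions~\ref{moment} and~\ref{admissible} hold. Then every limit in Theorem~\ref{thm-all} is of the form $h=h_\xi(\omega)$, where for each slope $p$ the function $h_p$ depends only on $\omega$, $p$ and $\lambda$. Moreover:
\begin{itemize}
\item[(i)] In case {\rm(A)},
\[
\frac{u_q(t,\cdot)}{u_q(t,0)}\to h_q\quad\text{as }t\to\infty,
\]
locally uniformly in $\P$-probability. For every $T$, the total variation distance between $Q_t$ and $P^{h_q}$ on $\F_T$ tends to $0$ in $\P$-probability.
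\item[(ii)] In case {\rm(B)} with $q=0$, suppose that $\P$ is rotation invariant, so that $\alpha_0(y)=a|y|$ for some $a>0$. Then, as $t\to\infty$,
\[
\Bigl(\omega,\frac{u_0(t,\cdot)}{u_0(t,0)}\Bigr)\to(\omega,h_{a\Theta})
\quad\text{and}\quad
(\omega,Q_t(\Gamma))\to(\omega,P^{h_{a\Theta}}(\Gamma))
\]
in law, for every $T$ and $\Gamma\in\F_T$. Here $\Theta$ is uniform on the unit circle and independent of $\omega$.
\end{itemize}
\end{thm}

\begin{rem}
The function $\log u_q$ solves $\partial_tv=\Delta v+|\nabla v|^2-V_\omega$. Thus Theorem~\ref{thm-plane}(i) is a ``one force, one solution'' statement for a planar viscous Hamilton--Jacobi equation with a time-independent random force. Part (ii) describes what replaces it without drift. The only information that escapes to infinity is one direction.
\end{rem}

\begin{rem}
The results leave several questions open. For $d\ge3$ we do not identify the limits. We do not prove almost sure convergence in Theorem~\ref{thm-plane}(i). For $q\ne0$ in the interior of $K_0$, we determine only the mean of $\xi$, so convergence in law is obtained only along subsequences. Hard obstacles are not treated.
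\end{rem}

Let us place these results among earlier studies. For Poissonian traps, Sznitman found the quenched asymptotics~\cite{S93} and the exponents $\alpha_\lambda$~\cite{S94}, and showed that the large deviation behavior of $Q_t$ changes at $\partial K_0$; see~\cite{S98}. Without drift, the particle ends up in a distant clearing. For Bernoulli obstacles, Ding and Xu~\cite{DX} proved that there is a single such clearing, and Ding, Fukushima, Sun and Xu~\cite{DFSX} found the distribution of the walk inside it. These works concern the large scale behavior or the final part of the path, and they rely on independence. The existence of limits of conditioned killed walks is studied, from a different angle, by Rey and Teixeira~\cite{RT}.

Stationary solutions are also called correctors or generalized Busemann functions. Their existence is known in wide generality from Damron and Hanson~\cite{DH}, Cardaliaguet and Souganidis~\cite{CS}, and Groathouse, Janjigian and Rassoul-Agha~\cite{GJR}. Convergence of finite time measures has been proved for directed polymers in $1+1$ dimensions by Bakhtin and Li~\cite{BL} and by Janjigian and Rassoul-Agha~\cite{JR}. There the environment is renewed at each time, and paths are ordered. Neither holds for static traps.

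We close with some comments on the proofs. Section~\ref{prelim} adapts known arguments: those of~\cite{S94,AS} for \eqref{shape}, and the averaging of~\cite{DH,CS} for existence. The main step for Theorem~\ref{thm-all} is the deterministic Lemma~\ref{lem-ratio}, which turns logarithmic asymptotics into a ratio limit. It is modeled on ratio limit theorems for Markov chains~\cite{KO} and on the extraction of a Bernoulli part~\cite{McD}. After that, stationarity of $v_t$ replaces any analysis of clearings. For Theorem~\ref{thm-plane} we apply a div--curl argument to the stream function of two solutions. Stream functions are a classical planar tool; see~\cite{KSW} for their use with Schr\"odinger equations.

\section{Lyapunov exponents and stationary solutions}\label{prelim}

Constants $C,c$ may depend on $d$, $q$ and $\lambda$. We write $B_R=B(0,R)$ and
\[
M(x)=1+\esssup_{B(x,4)}V_\omega^{1/2}.
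\]
By Assumption~\ref{moment}, $M(0)$ has a finite moment of order $2d$. Hence $\sup_{B_R}M=o(R)$ almost surely, by the Borel--Cantelli lemma. If $h>0$ solves $\Delta h=(V_\omega+\lambda)h$ in $B(x,2)$, then Harnack's inequality and the interior gradient estimate on balls of radius $1/M(x)$ give
\begin{equation}\label{grad}
|\nabla\log h|\le CM(x)\quad\text{on }B(x,1).
\end{equation}

Call a function $f$ \emph{tame} if $|f(x)-f(y)|\le C(M(x)+M(y))$ whenever $|x-y|\le1$. Almost surely, every tame function satisfies
\begin{equation}\label{equi}
|f(x)-f(y)|\le C(\omega)\,(R|x-y|)^{1/2}+o(R),\qquad x,y\in B_R .
\end{equation}
To see this, interpolate $f$ piecewise linearly on a fine lattice. The interpolation error and the gradient of the interpolant are bounded by $C\sup_{B(x,2)}M$. Then \eqref{equi} follows from the ergodic theorem and Morrey's inequality in $W^{1,2d}$. Consequently, if $f(ny)/n$ converges for all rational vectors $y$, then $f(R\,\cdot)/R$ converges locally uniformly.

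\begin{lem}\label{lem-shape}
The asymptotics \eqref{shape} hold. With
\[
a_\lambda(x,y)=-\log\inf_{|z-x|\le1}e_\lambda(z,y),
\]
we have $\alpha_\lambda(y)=\inf_n\E[a_\lambda(0,ny)]/n$.
\end{lem}

\begin{proof}
The strong Markov property shows that $a_\lambda$ satisfies the triangle inequality. Let $|x-y|\le1$ and $|z-x|\le 1$. With probability at least $e^{-CM(x)}$, a path from $z$ reaches $B(y,1)$ within time $1/M(x)$ without leaving $B(x,4)$. Hence $a_\lambda(x,y)\le CM(x)$, and $a_\lambda(0,\cdot)$ is tame.

By Kingman's theorem, $a_\lambda(0,ny)/n$ converges almost surely and in $L^1$. The limit is invariant under all translations, since $a_\lambda(x,x+ny)-a_\lambda(0,ny)$ is bounded in $L^1$. It is therefore the stated constant, which is subadditive, homogeneous and Lipschitz in $y$. By \eqref{equi} the convergence is uniform in the direction. Finally, \eqref{grad} gives $|a_\lambda(0,y)+\log e_\lambda(0,y)|\le CM(0)$ for $|y|>3$.
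\end{proof}

Every positive solution of \eqref{eq} satisfies, by optional stopping,
\begin{equation}\label{stop}
1\ge e_\lambda(0,y)\inf_{B(y,1)}h .
\end{equation}
By \eqref{shape} and \eqref{grad}, it grows at most exponentially. Thus $e^{-A_t-\lambda t}h(X_t)$ is a true martingale and $P^h$ is well defined.

\begin{lem}\label{lem-slope}
Every stationary solution has a slope $\xi$. It is translation invariant, independent of $\omega$, and belongs to $\partial K_\lambda$. The mean of $v(y)$ equals the mean of $\xi\cdot y$.
\end{lem}

\begin{proof}
By \eqref{grad} and Birkhoff's theorem, $v(ny)/n$ converges almost surely and in $L^1$. As in the previous proof, the limit is invariant under all translations. It is then additive in $y$, because
\[
v(ny+ny')=v(ny)+\bigl(v(ny+ny')-v(ny)\bigr).
\]
Together with \eqref{equi}, this gives the slope and the formula for the mean. For bounded $g$, the conditional expectation of $g(\xi)$ given $\omega$ is invariant, hence constant. This proves the independence.

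By \eqref{stop} and \eqref{shape}, $\xi\in K_\lambda$. Cover $\partial B_R$ by $CR^{d-1}$ unit balls with centers $y\in\partial B_R$. Stopping on $\partial B_R$ gives
\[
1\le\sum_ye_\lambda(0,y)\sup_{B(y,1)}h .
\]
If $\xi$ were an interior point of $K_\lambda$, the right side would tend to $0$ as $R\to\infty$.
\end{proof}

\begin{lem}\label{lem-exist}
In case {\rm(A)}, there is a stationary solution with slope $q$.
\end{lem}

\begin{proof}
The origin is an interior point of $K_\lambda$, so $q\ne0$. Let $\theta=q/|q|$, let $\sigma_l$ be the hitting time of the hyperplane $\{\theta\cdot x=l\}$, and set
\[
w_l(x)=E_x\bigl[e^{-A_{\sigma_l}-\lambda\sigma_l}\bigr],\qquad f(l)=\E[\log w_l(0)].
\]
The function $w_l$ is a positive solution in $\{\theta\cdot x<l\}$, and $w_l(x+y;\omega)=w_{l-\theta\cdot y}(x;\tau_y\omega)$. By \eqref{grad}, $f$ is Lipschitz on $[2,\infty)$.

Cover the hyperplane by unit balls centered at the points $y$ of a lattice in it. Then $w_l(0)\le\sum_ye_\lambda(0,y)$. On the hyperplane we have $\alpha_\lambda(y)\ge|q|l$ and $\alpha_\lambda(y)\ge c|y|$. Hence \eqref{shape} gives $\log w_l(0)\le-|q|l+o(l)$, and Fatou's lemma yields
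\begin{equation}\label{frate}
\limsup_{l\to\infty}f(l)/l\le-|q| .
\end{equation}

Define $v^l=\log(w_l/w_l(0))$ on $\{\theta\cdot x\le l-2\}$, and extend it to be constant in the direction $\theta$ beyond this half-space. Let $\mu_n$ be the law of $(\omega,v^l)$ with $l$ uniform in $[\sqrt n,n]$. By \eqref{grad}, the sequence $(\mu_n)$ is tight and $v^l(y)$ is uniformly integrable. Translation by $y$ only shifts $l$ by $\theta\cdot y$, so every limit point is a stationary solution.

Since $\E[v^l(y)]=f(l-\theta\cdot y)-f(l)$, the mean of $v(y)$ under $\mu_n$ is $-(\theta\cdot y)f(n)/n+o(1)$. By \eqref{frate}, the mean slope of a limit point is $r\theta$ with $r\ge|q|$. It lies in $K_\lambda$, and $q\in\partial K_\lambda$, so $r=|q|$. As $q$ is extreme, the slope equals $q$ almost surely.
\end{proof}

\section{Proof of the ratio limit theorem}

We first record two estimates. Since $u_q(s,y)\le e^{q\cdot y+|q|^2s}$, the Markov property gives
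\begin{equation}\label{mono}
u_q(t+s,x)\le e^{|q|^2s}u_q(t,x),\qquad s\ge0 .
\end{equation}
Let $t\ge2$ and $\rho=1/M(x)$. For $z,z'\in B(x,1)$ with $|z-z'|\le\rho$, the parabolic Harnack inequality and \eqref{mono} give
\[
u_q(t,z')\le Cu_q(t+\rho^2,z)\le C'u_q(t,z).
\]
Chaining these inequalities, we obtain
\begin{equation}\label{harnack}
|v_t(x)-v_t(y)|\le CM(x),\qquad |x-y|\le1,\ t\ge2 .
\end{equation}

Only the following crude asymptotics will be needed.

\begin{lem}\label{lem-growth}
Under Assumptions~\ref{moment} and~\ref{admissible}, almost surely, $\log u_q(t,x)=\lambda t+o(t)$ for every $x$.
\end{lem}

\begin{proof}
By \eqref{harnack}, we may take $x=0$. Split the expectation according to the position of $X_t$. For a large constant $L$,
\[
e^{-\lambda t}u_q(t,0)\le C\sum_{y\in d^{-1/2}\Z^d,\ |y|\le Lt}e^{q\cdot y}e_\lambda(0,y)+1 .
\]
Since $q\in K_\lambda$, the right side is $e^{o(t)}$ by \eqref{shape}.

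For the lower bound in case (A), take $h$ from Lemma~\ref{lem-exist}. Discarding the event $\{|X_t|>Lt\}$, we get for large $t$
\[
1=E_0\bigl[e^{-A_t-\lambda t}h(X_t)\bigr]\le e^{o(t)}e^{-\lambda t}u_q(t,0)+\tfrac12 .
\]
In case (B), for each $\e>0$ there is a ball centered at $0$ whose principal Dirichlet eigenvalue is below $\e$. Comparison with the eigenfunction gives $u_q(t,0)\ge c(\omega,\e)e^{-\e t}$.
\end{proof}

The next lemma is deterministic. The idea is that the time taken by the first $2n$ small steps of the path contains a binomial component, whatever the potential is.

\begin{lem}\label{lem-ratio}
Let $V\ge0$ be locally bounded, let $\lambda\ge0$, and put $U(t)=e^{-\lambda t}u_q(t,x)$. If $\log U(t)=o(t)$, then $U(t+s)/U(t)\to1$ locally uniformly in $s$.
\end{lem}

\begin{proof}
By \eqref{mono}, it suffices to show that $U(T+\delta)/U(T)\to1$ as $T\to\infty$, for each sufficiently small $\delta>0$.

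\emph{Step 1: a skeleton.} Let $\sigma_0=0$, and let $\sigma_i$ be the first time after $\sigma_{i-1}$ at which $X$ is at distance $\sqrt\delta$ from $X_{\sigma_{i-1}}$. Put $Y_i=X_{\sigma_i}$. The variables $(\sigma_i-\sigma_{i-1})/\delta$ are i.i.d., and by rotation invariance they are independent of $Y=(Y_i)$. Their law $\nu$ is that of the exit time from the unit ball. It has a mean $\bar\nu$, an exponential moment, and a density at least $c_0>0$ on $[1,3]$. Given $Y$, the pieces of the path between consecutive times $\sigma_i$ are independent. Define
\[
\nu_i(ds)=E_x\Bigl[e^{-(A_{\sigma_i}-A_{\sigma_{i-1}})};\ \frac{\sigma_i-\sigma_{i-1}}{\delta}\in ds\ \Big|\ Y\Bigr]\le\nu(ds),
\qquad m_j=\nu_{2j-1}*\nu_{2j}.
\]

\emph{Step 2: a Bernoulli part.} Let $\beta$ be the uniform law on $\{0,1\}$, and write $|m|$ for the mass of a measure $m$. We claim that there are nonnegative measures $m_j',m_j''$ such that
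\begin{equation}\label{split}
m_j=\beta*m_j'+m_j'',\qquad |m_j'|\le1,\qquad|m_j''|\le1-c_1,
\end{equation}
where $c_1=\min(c_0/8,c_0^2/4)$.

If $\nu_{2j-1}$ or $\nu_{2j}$ has mass below $1-c_0/8$, take $m_j'=0$. Otherwise, each of the two has density at least $c_0/2$ on $[1,3]$, outside a set of length at most $1/4$. Then $m_j$ has density at least $c_0^2/8$ on $[3,5]$. The uniform law on $[3,5]$ is the convolution of $\beta$ with the uniform law on $[3,4]$. So we can take for $m_j'$ the latter law multiplied by $c_0^2/4$. This proves \eqref{split}.

Let $n=\lfloor T/(8\bar\nu\delta)\rfloor$ and $k=\lfloor c_2n\rfloor$, where $c_2\le\bar\nu$ is a small constant depending only on $d$. Expand $m_1*\dots*m_n$ using \eqref{split}, and collect the terms containing at least $k$ factors $\beta$. For large $T$ this gives
\[
m_1*\dots*m_n=\beta^{*k}*m+m^\flat,\qquad
|m^\flat|\le\sum_{i<k}\binom ni(1-c_1)^{n-i}\le e^{-c_3n}.
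\]
Here $m$ and $m^\flat$ are nonnegative measures depending on $Y$, and $c_3>0$ depends only on $d$.

\emph{Step 3: a representation of $U$.} Set $u_q(s,\cdot)=0$ for $s<0$, and let $t\in[T/2,2T]$. By the strong Markov property at $\sigma_{2n}$,
\[
u_q(t,x)=E_x\Bigl[\int u_q(t-\delta s,Y_{2n})\,(m_1*\dots*m_n)(ds)\Bigr]
+E_x\bigl[e^{q\cdot X_t-A_t};\,\sigma_{2n}>t\bigr].
\]
Since $E_x[\sigma_{2n}]\le T/4$, we have $P_x(\sigma_{2n}>T/2)\le e^{-c_4n}$ with $c_4=c_4(d)>0$. By the Cauchy--Schwarz inequality, the last term is at most $e^{q\cdot x+4|q|^2T-c_4n/2}$. The contribution of $m^\flat$ is at most
\[
e^{-c_3n+2|q|^2T}E_x[e^{q\cdot Y_{2n}}]\le e^{q\cdot x-c_3n+2|q|^2T+n\delta|q|^2}.
\]
As $n$ is of order $T/\delta$, the sum of these two errors is at most $e^{-T}$ if $\delta$ is small and $T$ is large.

Let $b$ be the binomial law with parameters $k$ and $\pi=e^{-\lambda\delta}/(1+e^{-\lambda\delta})$. Multiplying by $e^{-\lambda t}$, we arrive at
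\begin{equation}\label{repr}
U(t)=\sum_{i=0}^kb(i)\,S(t-i\delta)+\vartheta(t),\qquad 0\le\vartheta(t)\le e^{-T},\quad t\in[T/2,2T],
\end{equation}
where
\[
S(r)=\Bigl(\frac{1+e^{-\lambda\delta}}2\Bigr)^ke^{-\lambda r}\,E_x\Bigl[\int u_q(r-\delta s,Y_{2n})\,m(ds)\Bigr]\ge0 .
\]

\emph{Step 4: conclusion.} Let $i_0$ maximize $b$, so that $b(i_0)\ge1/(k+1)$. Since $k\delta\le T/8$, \eqref{repr} gives
\[
S(r)\le(k+1)\,U(r+i_0\delta)\le e^{o(T)}\qquad\text{for }r\in[T-k\delta,T+\delta].
\]
Now compare \eqref{repr} at $t=T$ and $t=T+\delta$. The coefficient of $S(T-i\delta)$ is $b(i)$ in the first case and $b(i+1)$ in the second. Fix a small $\eta>0$. For $|i-\pi k|\le\eta k$ and large $k$,
\[
\frac{b(i+1)}{b(i)}=\frac{(k-i)\pi}{(i+1)(1-\pi)}=1+O(\eta).
\]
By Hoeffding's inequality, the remaining coefficients have total mass at most $4e^{-\eta^2k}$. Therefore
\[
|U(T+\delta)-U(T)|\le C\eta\,U(T)+e^{-\eta^2k+o(T)}+2e^{-T}.
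\]
Since $k$ is of order $T$ and $U(T)=e^{o(T)}$, the last two terms are $o(U(T))$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-all}]
(i) Fix a typical $\omega$ and consider
\[
U_t(s,x)=e^{-\lambda s}\,\frac{u_q(t+s,x)}{u_q(t,0)},
\]
which solves $\partial_sU=\Delta U-(V_\omega+\lambda)U$. By Lemmas~\ref{lem-growth} and~\ref{lem-ratio}, $U_t(s,x)/U_t(0,x)\to1$ for each $x$, locally uniformly in $s$. Together with \eqref{harnack}, this shows that $U_t$ is bounded above and below on compact sets, uniformly for large $t$. By interior H\"older estimates, the family is precompact as $t\to\infty$. Every limit point is independent of $s$, and is therefore a positive solution of \eqref{eq}. This proves (i).

(ii) Let $t_n\to\infty$. We have just seen that $\{v_{t_n}\}$ is almost surely precompact in $\CC$, so the laws of $(\omega,v_{t_n})$ are tight. For each test function $\varphi$, the functional
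\[
(\omega,v)\mapsto\int e^v\bigl(\Delta\varphi-(V_\omega+\lambda)\varphi\bigr)\,dx
\]
is continuous, and it tends to $0$ almost surely along $(\omega,v_{t_n})$. Hence every limit law is carried by solutions of \eqref{eq}.

The identity $u_q(t,x+y;\omega)=e^{q\cdot y}u_q(t,x;\tau_y\omega)$ shows that the law of $(\omega,v_t)$ is invariant. So every limit is a stationary solution. The same identity gives $\E[v_t(y)]=q\cdot y$, since $\log u_q(t,0)$ is integrable by Jensen's inequality. By \eqref{harnack}, this equality passes to the limit. Now apply Lemma~\ref{lem-slope}.

(iii) For $\Gamma\in\F_T$ and $R>0$, let
\[
\Psi_{\Gamma,R}(\omega,v)=E_0\bigl[e^{-A_T-\lambda T+v(X_T)};\ \Gamma\cap\{|X_T|\le R\}\bigr].
\]
This is continuous on $\Omega\times\CC$. Indeed, the Green function of a ball belongs to $L^{d/(d-1)}$, so convergence of potentials in $L^d_{\rm loc}$ implies convergence of $A_T$ in $P_0$-probability. By \eqref{density} and (i), almost surely,
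\[
Q_t\bigl(\Gamma\cap\{|X_T|\le R\}\bigr)-\Psi_{\Gamma,R}(\omega,v_t)\to0 .
\]
So the left probability converges in law, jointly with $\omega$, to $P^h(\Gamma\cap\{|X_T|\le R\})$. Taking for $\Gamma$ the whole space shows that the restriction to $\{|X_T|\le R\}$ is negligible as $R\to\infty$. This proves the convergence.

Finally,
\[
P^h(T_y<\infty)\le e_\lambda(0,y)\sup_{B(y,1)}h=\exp\{-\alpha_\lambda(y)+\xi\cdot y+o(|y|)\}.
\]
For each $\e>0$, this is summable over the points $y\in d^{-1/2}\Z^d$ with $\alpha_\lambda(y)-\xi\cdot y\ge\e|y|$. Almost surely, the path visits only finitely many of the corresponding balls. There are infinitely many such balls, so the diffusion is not recurrent. By the usual dichotomy~\cite[Section~2.8]{Pin}, $|X_s|\to\infty$. The last assertion follows.
\end{proof}

\section{Proof of the convergence in the plane}

In this section $d=2$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Planarity enters only through the following proposition.

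\begin{prop}\label{prop-unique}
For each $p\ne0$, there is at most one stationary solution with slope $p$. If it exists, it is the law of $(\omega,\log h_p(\omega))$ for a measurable function $h_p$.
\end{prop}

\begin{proof}
Take two such stationary solutions, possibly equal, and sample $v_1$ and $v_2$ from them independently given $\omega$. The law of $(\omega,v_1,v_2)$ is translation invariant. It suffices to show that $v_1=v_2$ almost surely, for then the two conditional laws are the same point mass. By ergodic decomposition, we may assume that the joint law is ergodic. We write $\mathbf E$ for its expectation, with stationary fields evaluated at the origin. Set
\[
h_i=e^{v_i},\qquad D=v_1-v_2,\qquad \ell=v_1+v_2,\qquad J=\nabla^\perp D .
\]
The fields $J$ and $\nabla\ell$ are stationary and continuous, and they are bounded by $CM$. Also $\dv J=0$, $D(x)=o(|x|)$, and $\ell(x)=2p\cdot x+o(|x|)$.

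\emph{Step 1: a stationary stream function.} The field $e^\ell\nabla D=h_2\nabla h_1-h_1\nabla h_2$ is divergence free. Hence there is $\psi\in C^1(\R^2)$ with
\[
\nabla\psi=e^\ell J,\qquad\text{and so}\qquad\dv(e^{-\ell}\nabla\psi)=0 .
\]
Because $p\ne0$, the gradient of $\psi$ decays exponentially in every half-strip pointing in the direction $-p$. Thus $\psi(x-rp)$ has a limit as $r\to\infty$, which does not depend on $x$. We normalize this limit to be $0$. Then
\[
\zeta(x):=e^{-\ell(x)}\psi(x)=\int_0^\infty e^{\ell(x-rp)-\ell(x)}\,p\cdot J(x-rp)\,dr
\]
is a stationary field, and
\begin{equation}\label{zeta}
\nabla\zeta=J-\zeta\nabla\ell .
\end{equation}

\emph{Step 2: an identity.} For $\e>0$, let $F$ be a primitive of
\[
F'(z)=\frac1{(\e+|z|)(1+\e|z|)} .
\]
The functions $F$, $F'$ and $zF'(z)$ are bounded. Let $\chi$ be a test function with integral $1$, and let $\chi_R=\chi(\cdot/R)$. Since $\dv J=0$,
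\[
R^2\,\mathbf E[J\cdot\nabla F(\zeta)]=-\mathbf E\int F(\zeta)\,J\cdot\nabla\chi_R\,dx=O(R).
\]
So $\mathbf E[J\cdot\nabla F(\zeta)]=0$. By \eqref{zeta}, this reads
\[
\mathbf E\bigl[F'(\zeta)|J|^2\bigr]=\mathbf E\bigl[\zeta F'(\zeta)\,J\cdot\nabla\ell\bigr].
\]
As $\e\downarrow0$, $F'(z)$ increases to $1/|z|$, while $zF'(z)\to\sgn z$ and $|zF'(z)|\le1$. Hence, with the convention $0/0=0$,
\begin{equation}\label{identity}
\mathbf E\Bigl[\frac{|J|^2}{|\zeta|}\Bigr]=\mathbf E\bigl[\sgn(\zeta)\,J\cdot\nabla\ell\bigr]<\infty .
\end{equation}

\emph{Step 3: $\zeta$ has constant sign.} By \eqref{identity}, the function $e^{-\ell}|\nabla\psi|^2/|\psi|=|J|^2/|\zeta|$ is almost surely locally integrable. Test the equation for $\psi$ against $\varphi\min(\psi^+/\e,1)$, where $\varphi\in C_c^\infty$. This gives
\[
\Bigl|\int\min(\psi^+/\e,1)\,e^{-\ell}\nabla\psi\cdot\nabla\varphi\Bigr|
\le\int_{\{0<\psi<\e\}}|\varphi|\,e^{-\ell}\frac{|\nabla\psi|^2}{\psi}.
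\]
The right side tends to $0$ with $\e$. So $\psi^+$ is itself a weak solution of $\dv(e^{-\ell}\nabla\psi^+)=0$. By Harnack's inequality, it is either positive everywhere or identically zero. The same holds for $\psi^-$. Thus $\sgn\zeta(x)$ does not depend on $x$, and by ergodicity it is deterministic.

\emph{Step 4: conclusion.} We have $J\cdot\nabla\ell=-\dv(D\,\nabla^\perp\ell)$. Since $D$ is sublinear, almost surely
\[
\int\chi_R\,J\cdot\nabla\ell\,dx=\int D\,\nabla^\perp\ell\cdot\nabla\chi_R\,dx=o(R^2).
\]
By the ergodic theorem, $\mathbf E[J\cdot\nabla\ell]=0$. In view of Step 3, the right side of \eqref{identity} vanishes. Hence $J=0$, and so $D\equiv D(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-plane}]
Let $\mu$ be a limit in Theorem~\ref{thm-all}(ii), and let $\mu^p$ be its conditional law given $\xi=p$. Since $\xi$ is invariant and independent of $\omega$, the measure $\mu^p$ is a stationary solution with slope $p$, for almost every $p$. Moreover $p\ne0$, because $p\in\partial K_\lambda$ and $0$ is an interior point of $K_\lambda$. By Proposition~\ref{prop-unique}, $\mu^p$ is the law of $(\omega,\log h_p(\omega))$. This proves the first assertion. In particular, $\mu$ is determined by the law of $\xi$.

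In case (A), $\xi$ takes values in $K_\lambda$ and its mean is the extreme point $q$. So $\xi=q$, and $(\omega,v_t)$ converges in law to $(\omega,\log h_q(\omega))$ as $t\to\infty$. The first coordinate is fixed and the limit is a function of it. By Lusin's theorem, the convergence therefore holds in probability. Along any subsequence on which it holds almost surely, Theorem~\ref{thm-all}(i) shows that the density \eqref{density} converges pointwise to the density of $P^{h_q}$. Scheff\'e's lemma gives the convergence in total variation. This proves (i).

In the setting of (ii), the law of $(\omega,v_t)$ is rotation invariant, and hence so is the law of $\xi$. As $\xi\in\partial K_0$, it is uniform on the circle of radius $a$. So there is only one limit point, and (ii) follows from Theorem~\ref{thm-all}(ii) and (iii).
\end{proof}

\section{Examples}

We apply the theorems to the two models considered in~\cite{F09}. In both, $W\ge0$ is bounded, compactly supported, and not almost everywhere zero. The number of traps that meet a unit cube has exponential moments, so Assumption~\ref{moment} holds. Every ball is free of traps with positive probability, so $N(E)>0$ for $E>0$.

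\subsection{Poissonian obstacles}\label{Poisson}

Let $V_\omega(x)=\sum_iW(x-\omega_i)$, where $\{\omega_i\}$ is a homogeneous Poisson process and $W$ is radial. Then $\alpha_\lambda(y)=a(\lambda)|y|$, and $a(0)>0$ by~\cite{S94}.

The function $a$ is nondecreasing, is concave by H\"older's inequality, and satisfies $a(\lambda)\ge\sqrt\lambda$. It is also continuous at $0$. Indeed, $a_\lambda(0,y)\downarrow a_0(0,y)$ as $\lambda\downarrow0$ by Dini's theorem, and the infimum formula of Lemma~\ref{lem-shape} applies. Hence every $q$ with $|q|\ge a(0)$ falls under case (A) for some $\lambda$, and every other $q$ falls under case (B).

\begin{thm}
For this model with $d=2$, the following hold.
\begin{itemize}
\item[(i)] If $|q|\ge a(0)$, then on every $\F_T$ the measure $Q_t$ converges to $P^{h_q}$ in total variation, in $\P$-probability. Under the limit, $X_s/|X_s|\to q/|q|$.
\item[(ii)] If $|q|<a(0)$, there is no sequence $t_n\to\infty$ along which $Q_{t_n}(\Gamma)$ converges in $\P$-probability for all $\Gamma\in\F_1$.
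\item[(iii)] If $q=0$, then for every $T$ and $\Gamma\in\F_T$, $Q_t(\Gamma)$ converges in law to $P^{h_{a(0)\Theta}}(\Gamma)$, jointly with $\omega$. Here $\Theta$ is uniform and independent of $\omega$. Under the limit, $X_s/|X_s|\to\Theta$.
\end{itemize}
\end{thm}

\begin{proof}
Parts (i) and (iii) follow from Theorem~\ref{thm-plane} and Theorem~\ref{thm-all}(iii). Suppose that a sequence as in (ii) exists, and pass to a subsequence as in Theorem~\ref{thm-all}. Then the restriction of $P^h$ to $\F_1$ is a function of $\omega$. Its density $e^{-A_1}h(X_1)$ determines $h$, so the slope $\xi$ is a function of $\omega$. Being also independent of $\omega$, it is equal to its mean $q$. This contradicts $|\xi|=a(0)>|q|$.
\end{proof}

\subsection{Perturbed lattice traps}

Let $V_\omega(x)=\sum_{z\in\Z^d}W(x-z-\omega_z-\Upsilon)$, where the $\omega_z$ are i.i.d.\ with density proportional to $\exp\{-|x|^\gamma\}$, $\gamma>0$. This is the model of~\cite{F09b}, with an independent uniform shift $\Upsilon\in[0,1)^d$ added to make it stationary under $\R^d$.

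We check that $\alpha_0(y)>0$ for $y\ne0$. Divide space into cubes of large side $L$. Call a cube good if the trap issued from its central lattice point is contained in it. Given $\Upsilon$, these events are independent, with probability close to $1$. By a Peierls argument, almost surely, for large $|y|$ every path from $0$ to $B(y,1)$ meets at least $c|y|$ good cubes. A particle entering a good cube is killed with probability at least $c'>0$ before it leaves the union of that cube and its neighbors. During this time it meets boundedly many cubes. The strong Markov property then gives $e_0(0,y)\le e^{-c''|y|}$, as required.

Thus Theorem~\ref{thm-all} applies to this model in every dimension, and Theorem~\ref{thm-plane} applies in the plane. In particular, for $d=2$ and no drift, every limit point of the law of the surviving particle is $P^{h_\xi}$, where $\xi\in\partial K_0$ is centered and independent of the traps.

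\end{document}
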